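\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\bw}{{\bf w}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The confinement threshold of lattice gauge theories in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Wilson's lattice gauge theory on $\Z^d$ at inverse coupling $\beta$, with gauge group any compact matrix group that contains a non-trivial scalar, such as $SU(N)$. Mean-field theory predicts that in high dimension Wilson loops change from an area law to a perimeter law as $2(d-1)\beta$ crosses an explicit constant $b_*$. We prove this. For each $\varepsilon>0$ and all large $d$, every periodic Gibbs state obeys an area law if $2(d-1)\beta\le b_*-\varepsilon$, and a perimeter law if $2(d-1)\beta\ge b_*+\varepsilon$. Both statements are derived from an entropy bound on the partition function, modelled on Galvin's bound for spin systems. We pass from that bound to Wilson loops by reflection positivity, which we establish for all periodic Gibbs states.
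\end{abstract}

\section{Introduction and statement of results}

Let $G$ be a closed subgroup of $U(N)$ containing a scalar matrix $\omega\neq1$, which we may take to be a root of unity. For $N\times N$ matrices set
$$
\tau(A)=\tfrac1N\operatorname{tr}A,\qquad \ip AB=\re\tau(A^*B),\qquad \|A\|^2=\ip AA .
$$
A {\em configuration} assigns $U_{xy}\in G$ to each oriented edge, or {\em link}, of $\Z^d$, with $U_{yx}=U_{xy}^*$. The {\em holonomy} $U_\gamma$ of a path $\gamma$ is the ordered product along it. Wilson's lattice gauge theory \cite{Wilson} has density proportional to $e^H$ with respect to product Haar measure, where
$$
H=\beta\sum_p\re\tau(U_p),
$$
the sum is over unoriented unit squares ({\em plaquettes}), and $\beta>0$. A Gibbs state is {\em periodic} if it is invariant under a sublattice of full rank. Given a Gibbs state, write $W(R,T)$ for the expectation of $\re\tau(U_\gamma)$, where $\gamma$ bounds an $R\times T$ rectangle in a coordinate plane.

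In Wilson's criterion, quarks are confined if $W$ decays exponentially in the area $RT$, and are not confined if it decays only exponentially in the perimeter. Osterwalder and Seiler \cite{OS} proved the following.

\begin{thm}\label{thm-OS}
For each $d\ge2$ and all sufficiently small $\beta$ there are $c,C>0$ such that $|W(R,T)|\le Ce^{-cRT}$.
\end{thm}

How far this regime extends is a basic question about the model. Cao, Nissim and Sheffield \cite{CNS1,CNS2} have enlarged it, for $U(N)$ and $SU(N)$ to $\beta\le cN^2/d$ in our normalization, with $c$ a small constant. In the other direction, Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS} proved a perimeter law for $U(1)$ when $d=4$ and $\beta$ is large. Borgs and Seiler \cite{BS} proved deconfinement for non-abelian groups when one direction of the lattice is finite. None of these results locates the transition.

In high dimension there is a precise prediction. It goes back to the mean-field calculations of Wilson \cite{Wilson} and of Balian, Drouffe and Itzykson \cite{BDI}; see \cite{DZ} for a survey. Each link lies in $D=2(d-1)$ plaquettes, and we put
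$$
b=D\beta .
$$
Let $I(M)$ be the least relative entropy, with respect to Haar measure, of a probability measure on $G$ with mean $M$ (and $\infty$ if there is none). Set
$$
q(M)=\tau\big((MM^*)^2\big),\qquad f_b(M)=\frac b4\,q(M)-I(M),\qquad b_*=\inf_{M\ne0}\frac{4I(M)}{q(M)} .
$$
The prediction is that confinement is lost at $b=b_*$. Our main result confirms it.

\begin{thm}\label{thm-main}
For every $G$ as above and every $\varepsilon>0$ there are $d_0$ and $c,C>0$ such that the following holds for all $d\ge d_0$ and all periodic Gibbs states.
\begin{enumerate}
\item[(a)] If $b\le b_*-\varepsilon$, then $|W(R,T)|\le e^{-cRT}$ whenever $\max(R,T)\ge5d^2$.
\item[(b)] If $b\ge b_*+\varepsilon$, then $W(R,T)\ge e^{-C(R+T)}$ for all even $R$ and $T$.
\end{enumerate}
\end{thm}

As an example take $G=SU(2)$. The possible means are $mg$ with $0\le m\le1$ and $g\in G$, so
$$
b_*=\inf_{0<m<1}\ \frac4{m^4}\,\sup_{h}\left(hm-\log\frac2\pi\int_0^\pi e^{h\cos t}\sin^2t\,dt\right),
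$$
which is numerically about $16.96$. The threshold for $\beta$ is therefore $(b_*/2+o(1))/d$.

\medskip

Our starting point is the method of Galvin \cite{Galvin}, which builds on \cite{Kahn,GT}. He bounds the partition function of a spin system, with weights that may vary from place to place, by a product of local partition functions. To do so he expands the entropy of a random configuration, freezes the neighbours of each vertex, and applies Jensen's inequality to the weighted one-vertex problem that remains. His theorem does not cover an interaction among four links, but the argument can be adapted. Let $F(\beta)$ be the limit of $\log Z$ divided by the number of links, where $Z$ is the partition function of a large box. Let $\varphi(b)=\max f_b$.

\begin{thm}\label{thm-bound}
We have $F(\beta)\ge\varphi(b)$ for all $d\ge2$ and $\beta>0$. As $d\to\infty$ we have $F(\beta)\le\varphi(b)+o(1)$, uniformly for bounded $b$.
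\end{thm}

Mean-field approximations of this kind are known for spin systems \cite{BC,BM}. What matters here is that this one decides confinement. Below $b_*$ we turn it into a bound for partition functions with plaquette-dependent weights, and this gives the area law. Above $b_*$ we use the case of near equality in its proof to extract an almost flat connection, and this gives the perimeter law.

Both steps need a second tool. A {\em mirror} is a hyperplane $x_i=a$ or $x_i\pm x_j=a$ with $a\in\Z$. A measure is {\em reflection positive} if $\E[f\cdot\theta f]\ge0$ whenever $\theta$ is the reflection in a mirror and $f$ is a real function of the links in one of the two closed half-spaces. The usual proofs of this property take place on a torus, and axis and diagonal mirrors require different tori. We need all mirrors at once.

\begin{thm}\label{thm-RP}
For $d\ge2$ and $\beta>0$, every periodic Gibbs state is invariant under all automorphisms of $\Z^d$ and is reflection positive.
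\end{thm}

We prove Theorems \ref{thm-bound} and \ref{thm-RP} in Sections \ref{sec-bound} and \ref{sec-RP}, and Theorem \ref{thm-main} in Sections \ref{sec-area} and \ref{sec-per}. We use standard facts about Gibbs states \cite{Georgii} without comment. In particular they are gauge invariant, and changing the boundary condition of a box of side $L$ changes logarithms of densities and of partition functions by a {\em surface term} $O(L^{d-1})$.

Theorem \ref{thm-main} leaves a window around $b_*$ whose width tends to $0$, and it says nothing about $d=4$. We expect that the window can be closed.

\begin{conj}
For large $d$ there is a $\beta_c$ such that the area law holds for all $\beta<\beta_c$ and the perimeter law holds for all $\beta>\beta_c$.
\end{conj}

\section{Proof of Theorem \ref{thm-bound}}\label{sec-bound}

Write $\Ent$ for relative entropy with respect to (product) Haar measure. The one-link partition function with weight $J$ is $e^{\Lambda(J)}=\int_Ge^{\ip JU}dU$. By Jensen's inequality, a law $\nu$ on $G$ with mean $M$ satisfies
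\begin{equation}\label{jensen}
\Ent(\nu)\ge\ip JM-\Lambda(J).
\end{equation}
Equality holds for the law proportional to $e^{\ip JU}$, whose mean is $\nabla\Lambda(J)$. So $I(M)=\ip JM-\Lambda(J)$ when $M=\nabla\Lambda(J)$. Both $\Lambda$ and $\nabla\Lambda$ are $1$-Lipschitz.

Since $\omega\in G$, Haar measure has mean $0$. Hoeffding's lemma then gives $I(M)\ge\|M\|^2/2$, so $2\le b_*<\infty$. The function $\varphi$ is non-decreasing, vanishes for $b\le b_*$, and is positive for $b>b_*$.

For the lower bound, orient every link from its even end to its odd end, and give the links independent laws with mean $M$ and relative entropy $I(M)$. Each $\tau(U_p)$ has mean $q(M)$, and there are $D/4$ plaquettes per link. Jensen's inequality gives $F(\beta)\ge f_b(M)$.

For the upper bound let $\mu$ be any Gibbs state invariant under all automorphisms. Its marginal on a box has density $e^H/Z$ up to a surface term, so
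\begin{equation}\label{variational}
F(\beta)=\frac b4\,\E\re\tau(U_p)-s,
\end{equation}
where $s\ge0$ is the limit of the relative entropy per link.

A {\em staple} of a link $\ell$ is the holonomy of the other three sides of a plaquette containing $\ell$, taken with the same endpoints as $\ell$. Let $S_\ell$ be the average of the $D$ staples. Given all other links, $U_\ell$ has density proportional to $e^{\ip{bS_\ell}U}$, and so has mean
$$
M_\ell=\nabla\Lambda(bS_\ell).
$$

Expand the relative entropy of a box by the chain rule, revealing the links in order of independent uniform times in $[0,1]$ (the random order is borrowed from \cite{Rad}). Let $J_\ell$ be $b$ times the average of those staples of $\ell$ that are completely revealed before $\ell$, or $0$ if there are none. By (\ref{jensen}), the term of $\ell$ in the chain rule is at least $\E[\ip{J_\ell}{U_\ell}-\Lambda(J_\ell)]$. The staples of $\ell$ use disjoint sets of links. So if $\ell$ has time $t$, each is included independently with probability $t^3$, and it follows that $\E\|J_\ell-bS_\ell\|=o(1)$. Hence
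\begin{equation}\label{entropy}
s\ge\E\big[\ip{bS_\ell}{U_\ell}-\Lambda(bS_\ell)\big]-o(1)=\E I(M_\ell)-o(1).
\end{equation}

Two links lie in at most one common plaquette. So, given the links outside $p$, the joint density of the four links of $p$ is within a factor $1+O(\beta)$ of a product. This gives $\E\tau(U_p)=\E\tau(M_p)+o(1)$, where $M_p$ is the product of the four matrices $M_\ell$. Let $p$ have vertices $x,y,w,y'$ in cyclic order, and put $Q_{xy}=M_{xy}M_{xy}^*$. Expanding the squares shows that $\re\tau(M_p)=\frac14\sum_{\ell\in p}q(M_\ell)-\Xi$, where
$$
\Xi=\tfrac14\|Q_{yx}-Q_{yw}\|^2+\tfrac14\|Q_{y'x}-Q_{y'w}\|^2+\tfrac12\|M_{xy}M_{yw}-M_{xy'}M_{y'w}\|^2 .
$$
With (\ref{variational}) and (\ref{entropy}) we obtain
\begin{equation}\label{stability}
F(\beta)\le\E f_b(M_\ell)-\frac b4\,\E\,\Xi+o(1),
\end{equation}
which is at most $\varphi(b)+o(1)$. \qed

\section{Proof of Theorem \ref{thm-RP}}\label{sec-RP}

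Let $\mu$ be a periodic Gibbs state. Put $k(g)=e^{\beta\re\tau(g)}$. Expanding the exponential shows that every irreducible character of $G$ occurs in $k$ with a positive coefficient, because each occurs in some tensor product of copies of the defining representation and its conjugate.

\medskip\noindent{\em Step 1: symmetry of a slab.}
For a link $\ell$ in $\{x_1=0\}$ let $X_\ell=U_\ell$, and let $X'_\ell$ be its staple in direction $e_1$. We show that $(X,X')$ and $(X',X)$ have the same law.

Fix a finite set $A$ of such links and put $k_A(X,X')=\prod_{\ell\in A}k(X_\ell^*X'_\ell)$. By the Stone--Weierstrass theorem it is enough to show that $\E[a/k_A]=0$ for each real antisymmetric polynomial $a(X,X')$ in the entries of these matrices and their conjugates. After averaging we may assume that $a$ is gauge invariant. Regard $k_A$ and $a$ as integral operators on $L^2(G^A)$. Then $k_A$ is a positive scalar on each isotypic component, so $B=k_A^{-1/2}ak_A^{-1/2}$ is antisymmetric of finite rank. Thus $\|1+tB\|_{\rm op}\le1+Ct^2$ for real $t$.

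Let $m$ be a period of $\mu$ that is large compared with the diameter of $A$. In a box of side $L$, multiply $e^H$ by the $n\sim(L/m)^d$ translates of $1+ta/k_A$ by $m\Z^d$, with $|t|$ small. Call the resulting partition function $Z(t)$. By Jensen's inequality under $\mu$,
$$
\log Z(t)-\log Z(0)\ge n\,\E\log(1+ta/k_A)-O(L^{d-1}).
$$
Now set the links in direction $1$ to the identity by a gauge transformation, and close the box periodically in that direction. Up to a surface term, $Z(t)$ becomes $\operatorname{Tr}\prod_{j=1}^L({\bf T}O_j)$. Here ${\bf T}={\bf K}^{1/2}{\bf V}{\bf K}^{1/2}\ge0$, where ${\bf K}$ is the product of the kernels $k$ between consecutive layers and ${\bf V}$ is multiplication by the weight of a layer. Each $O_j$ is a tensor product of identities and copies of $1+tB$, with $n$ copies in all. H\"older's inequality for Schatten norms bounds the trace by $(1+Ct^2)^n\operatorname{Tr}{\bf T}^L$. So $\E\log(1+ta/k_A)\le Ct^2$ for both signs of $t$, and $\E[a/k_A]=0$.

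By gauge invariance, $\mu$ and its image under $x_1\mapsto1-x_1$ have the same marginal on the slab $0\le x_1\le1$.

\medskip\noindent{\em Step 2: a slab determines the state.}
Suppose we know the marginal of a Gibbs state on $0\le x_1\le j$, with $j\ge1$. Take a finite set $A$ of links in $\{x_1=j\}$, and let $P_\ell$ be $U_\ell$ times the inverse of its staple in direction $e_1$. Let $\Theta$ replace $U_\ell$ by $g_\ell U_\ell$ for $\ell\in A$. The Gibbs property gives $\E[\phi\circ\Theta^{-1}]=\E[\phi\, e^{H\circ\Theta-H}]$. Moreover $e^{H\circ\Theta-H}$ is a positive function of the slab times $\prod_{\ell\in A}k(g_\ell P_\ell)/k(P_\ell)$. So we know
$$
\E\Big[\phi\prod_{\ell\in A}k(g_\ell P_\ell)/k(P_\ell)\Big]
$$
for all $g\in G^A$ and all local continuous functions $\phi$ of the slab. The translates of $k$ span a dense subspace of $C(G)$, so we know the joint law of the slab and the $P_\ell$. By gauge invariance this determines the marginal on $0\le x_1\le j+1$. The same argument applies downwards.

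Steps 1 and 2 show that every periodic Gibbs state is invariant under the reflections $x_i\mapsto2j+1-x_i$, and hence under $2\Z^d$.

\medskip\noindent{\em Step 3: positivity.}
We perturb the model on a torus adapted to one mirror; a related device appears in \cite{Qiu}. We may assume that the mirror is $h=0$, with $h=x_1$ or $h=x_1+x_2$. Let $f$ be a local continuous function of the links in $\{h\ge0\}$, and put $\phi=f\cdot\theta f$. Fix a large even $m$ and let $Y=\{y\in2\Z^d:h(y)\equiv m\bmod 2m\}$.

Let $L$ be a multiple of $2m$. Form the torus whose periods are $L$ times the lattice vectors in the mirror, together with $2Le_1$ or $L(e_1+e_2)$ respectively. Then $\theta$ fixes the levels $h=0$ and $h=L$, and these cut the torus in two. A plaquette that crosses one of them has weight $e^{\beta\ip A{\theta A}}$, with $A$ the holonomy of its two links on one side. Expanding the exponential shows that the torus measure is reflection positive for $\theta$.

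This remains true after multiplying the density by $e^{-t\Sigma}$, where $\Sigma$ is the sum of the translates $\phi^y$, $y\in Y$. Indeed $\Sigma$ is symmetric and none of its terms meets the two levels. Let $n$, which is of order $L^d$, be the number of terms. By convexity in $t$, and then by Jensen's inequality under $\mu$,
$$
-t\,\E_t\Sigma\ge\log\E_0e^{-t\Sigma}\ge-tn\,\mu(\phi)-O(L^{d-1}),
$$
where $\E_t$ refers to the perturbed torus. Take $t=L^{-1/2}$ and let $L\to\infty$ along a subsequence. The limit $\nu$ is a periodic Gibbs state with $\nu(\phi)\ge0$ and $\nu(\phi^y)\le\mu(\phi)$ for $y\in Y$. Since $\nu$ is invariant under $2\Z^d$, we conclude that $\mu(\phi)\ge0$.

\medskip\noindent{\em Step 4: invariance.}
Consider a $\theta$-invariant reflection positive measure, and a translation that preserves it and is not parallel to the mirror. We observe that
\begin{equation}\label{invariant}
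\text{if $g\in L^2$ is invariant under this translation, then }\theta g=g .
\end{equation}
Indeed, approximating $g$ by local functions and translating them shows that $g$ is measurable in each half-space. So is $u=g-\theta g$, and then $0\le\E[u\,\theta u]=-\E u^2$.

Apply (\ref{invariant}) to the density of $\mu$ with respect to $(\mu+\theta\mu)/2$. It gives $\theta\mu=\mu$. The reflections we have treated generate all automorphisms of $\Z^d$. \qed

\section{Proof of Theorem \ref{thm-main}(a)}\label{sec-area}

Let $b\le b_*-\varepsilon$ and let $\mu$ be a periodic Gibbs state. Constants in this section depend only on $G$ and $\varepsilon$, unless we say otherwise. Call direction $d$ {\em vertical}, and call a plaquette vertical if it contains a vertical link.

As in \cite{Fr,DF}, we multiply the vertical links by central spins. This produces a spin system with random couplings in each horizontal layer. We show that the couplings almost always have small operator norm, and deduce that these spin systems are disordered.

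Put $\kappa=\varepsilon/(2b_*)$, so that $b/(1-\kappa)<b_*$. The first lemma is where Theorem \ref{thm-bound} is used.

\begin{lemma}\label{lem-weights}
Let ${\cal P}$ be a finite set of vertical plaquettes, each with an orientation and a complex weight $w_p$, where $|w_p|\le w$. Then
$$
\log\E\exp\sum_{p\in{\cal P}}\re\big(w_p\tau(U_p)\big)\le\left(\frac{w^2}{2\kappa}+o(1)\right)|{\cal P}|,
$$
where $o(1)\to0$ as $d\to\infty$, uniformly in everything else.
\end{lemma}

\pf
A {\em pattern} $\bw$ is a set of vertical plaquettes with weights taken from the given $w_p$ and their conjugates. For a periodic pattern, let $\rho(\bw)$ be its number of plaquettes per site. Let $\Pi(\bw)$ be the limiting increase of $\log Z$ per site when its terms are added to $H$.

Put ${\cal P}$ in the interior of a box. Reflect it repeatedly in the faces of the box, and of the doubled boxes, using Theorem \ref{thm-RP} and Cauchy--Schwarz each time. This shows that the left side of the lemma is at most $|{\cal P}|\,\Pi(\bw)/\rho(\bw)$ for the resulting periodic pattern. So it suffices to bound $a=\sup\Pi/\rho$, taken over non-empty periodic patterns.

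Consider a family of parallel mirrors $h\in\Z$, where $h=x_i$, or $h=x_i\pm x_j$ with $i,j<d$. No vertical plaquette crosses such a mirror. Let $\bw^{(m)}$ be the pattern obtained by keeping $\bw$ on $m\le h\le m+1$ and extending it by reflection; we call this a {\em fold}. The chessboard estimate \cite{FILS} says that on a reflection positive torus, the expectation of a product of functions of the slabs is at most the geometric mean of the expectations of their reflected versions. We apply it on the tori of Section \ref{sec-RP}, sharing a term that lies in a mirror equally between the two adjacent slabs. It gives
\begin{equation}\label{fold}
\Pi(\bw)\le\avg_m\Pi(\bw^{(m)}),\qquad\text{while}\qquad\rho(\bw)=\avg_m\rho(\bw^{(m)}).
\end{equation}

Folding in all $d$ axis directions produces {\em cube patterns}, those invariant under all axis mirrors. They are determined by their restrictions to $[0,1]^d$, so there are finitely many. By (\ref{fold}), $a$ is attained by a cube pattern. Call a pattern {\em optimal} if $\Pi=a\rho$. By (\ref{fold}) again, every fold of an optimal pattern is optimal.

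We claim that some optimal pattern contains every vertical plaquette. The argument is in the manner of \cite{CL}. The vertical plaquettes of $[0,1]^d$ correspond to the edges of $[0,1]^{d-1}$. Take an edge present in some optimal cube pattern, and a generic point $v$ very near its midpoint. Order the edges by the distance of their midpoints from $v$. Choose an optimal cube pattern containing the longest possible initial segment, and suppose that $e$ is the first edge it misses.

The reflections in $x_i=x_j$ and $x_i+x_j=1$ generate a group transitive on these edges. The closed chamber containing $v$ meets an orbit only in its point nearest to $v$. So one of these mirrors strictly separates $v$ from the midpoint of $e$. Fold using the adjacent slab on the side of $v$, and then fold along the axes, keeping $[0,1]^d$. Each edge on the far side now copies an earlier edge, and the others are unchanged. The new optimal pattern contains $e$ and all earlier edges. This contradiction proves the claim.

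Let $\Sigma$ be the sum of the terms of this full pattern in a box. By H\"older's inequality,
$$
\int e^{H+\Sigma}\le\left(\int e^{H/(1-\kappa)}\right)^{1-\kappa}\left(\int e^{\Sigma/\kappa}\right)^{\kappa}.
$$
Under Haar measure the holonomies of the vertical plaquettes are independent and uniform, as one sees by revealing the horizontal links layer by layer. So by Hoeffding's lemma the last factor is at most $e^{w^2/(2\kappa)}$ per plaquette. There are $d$ links and $d-1$ vertical plaquettes per site, and $F(\beta)\ge0$. Hence $a\le w^2/(2\kappa)+2F(\beta/(1-\kappa))$. The last term is $o(1)$ by Theorem \ref{thm-bound}. \qed

\medskip

For adjacent $x,y\in\Z^{d-1}$ and $t\in\Z$, let $J^t_{xy}=\tau(U_p)$, where $p$ visits $(x,t)$, $(x,t+1)$, $(y,t+1)$, $(y,t)$ in this order. Put $J^t_{xy}=0$ for non-adjacent pairs. The matrix $J^t$ is Hermitian, and each row has at most $D$ non-zero entries, of modulus at most $1$.

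Partition $\Z^{d-1}$ into cubic {\em blocks} of side $L=d^2$. Distances between blocks are measured in the sup norm on the lattice of blocks. Let $B^+$ be the union of the blocks within distance $1$ of $B$. Call $(B,t)$ {\em good} if the restriction of $\beta J^t$ to $B^+$ has operator norm at most $1/10$, and {\em bad} otherwise.

\begin{lemma}\label{lem-bad}
For large $d$, if the $n$ sets $B_i^+\times\{t_i\}$ are disjoint, then the probability that all the $(B_i,t_i)$ are bad is at most $e^{-cd^2n}$.
\end{lemma}

\pf
We first find a simple witness for badness, as in \cite{BL}. Put $\eta=1/(10b_*)$ and $A=e^{2/\eta}$. If $(B,t)$ is bad, there are a sign $\sigma$ and a unit vector $v$ supported on $B^+$ with $\sigma v^*Jv\ge\eta D$, where $J=J^t$. For $\lambda>0$ let $X_\lambda=\{x:\lambda/A<|v_x|\le\lambda\}$ and $z_\lambda=v{\bf 1}_{X_\lambda}/\lambda$. Then
$$
\int_0^\infty\sigma z_\lambda^*Jz_\lambda\,\lambda\,d\lambda=\sigma\sum_{x,y}\bar v_xJ_{xy}v_y\left(\log A-\Big|\log\frac{|v_x|}{|v_y|}\Big|\right)_+\ge\eta D\log A-D=D,
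$$
where we used $rs|\log(r/s)|\le(r^2+s^2)/2$. Also $\int_0^\infty|X_\lambda|\lambda\,d\lambda\le A^2/2$. So for some $\lambda$ with $X_\lambda\neq\emptyset$ we have $\sigma z_\lambda^*Jz_\lambda\ge2\alpha D|X_\lambda|$, where $\alpha=A^{-2}$.

Pass to a suitable connected component, and round the entries to a fixed $\alpha/2$-net of the unit disc. We obtain a non-empty connected $X\subseteq B^+$ and a vector $z$ on $X$, with entries in the net, such that
$$
\sigma z^*Jz\ge\alpha D|X| .
$$
The left side is at most $|X|^2$, so $|X|\ge\alpha D$. The number of possible witnesses $(X,z,\sigma)$ with $|X|=m$ is at most $(3L)^d(Cd)^m$.

Fix a witness for each $i$. Apply Lemma \ref{lem-weights} to the plaquettes over the edges $xy$ inside the sets $X_i$, with weights $\kappa\alpha\sigma\bar z_xz_y$. There are at most $D|X_i|/2$ such edges in $X_i$. By Markov's inequality, all the witnesses occur with probability at most
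$$
\prod_i\exp\left\{-\left(\kappa\alpha^2-\frac{\kappa\alpha^2}2-o(1)\right)\frac{D|X_i|}2\right\}\le\prod_ie^{-cd|X_i|}.
$$
Summing over witnesses completes the proof, since $\sum_{m\ge\alpha D}(3L)^d(Cd)^me^{-cdm}\le e^{-c'd^2}$. \qed

\medskip

For each $t$ consider spins $s_x$ in the cyclic group generated by $\omega$, with weight
\begin{equation}\label{spins}
\exp\Big\{\beta\sum_{xy}\re(s_xJ^t_{xy}\bar s_y)\Big\},
\end{equation}
the sum being over edges of $\Z^{d-1}$.

\begin{lemma}\label{lem-mix}
Let $d$ be large, let $(B,t)$ be good, and let $B\subseteq\Delta\subseteq B^+$. Fix two boundary conditions outside $\Delta$ that agree on $B^+\setminus\Delta$. Then the two resulting laws of the spins in $B$ are within $e^{-cd^2}$ in total variation.
\end{lemma}

\pf
We use the Gaussian decomposition of \cite{BB}, and view ${\mathbb C}^\Delta$ as a real Euclidean space. Since $|s_x|=1$, we may add $1/8$ to the diagonal of the interaction. The first law on $\Delta$ is then proportional to $\exp(\frac12s\cdot Ks+h\cdot s)$, where $K$ is positive definite with norm at most $1/4$. The second is the same with a field $h'$. The difference $h-h'$ is bounded by $2b$ at each site, and vanishes at sites less than $L$ from $B$.

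Let $\psi=Ks+K^{1/2}g$, with $g$ a standard Gaussian vector. Given $\psi$, the spins are independent, with fields $\psi_x+h_x$ and means $m(\psi_x+h_x)$ for a $1$-Lipschitz function $m$. The law of $\psi$ is stationary for the Langevin equation
$$
d\psi=\big(-\psi+Km(\psi+h)\big)\,du+(2K)^{1/2}\,d{\cal B}_u .
$$
Set $\|v\|_*^2=\sum_xe^{-2\gamma\,{\rm dist}(x,B)}|v_x|^2$, where $e^\gamma-1=1/(4b_*)$. The off-diagonal part of $K$ has range one and absolute row sums at most $b$. So by Schur's test $K$ has norm at most $1/2$ for $\|\cdot\|_*$.

Run stationary solutions for $h$ and $h'$ with the same Brownian motion. Their difference $v$ satisfies $\frac d{du}\|v\|_*\le-\frac12\|v\|_*+\frac12\|h-h'\|_*$. Letting $u\to\infty$ gives a coupling with $\|\psi-\psi'\|_*\le\|h-h'\|_*$. The total variation distance is therefore at most
$$
\E\sum_{x\in B}|\psi_x-\psi'_x|\le L^d\cdot2b(3L)^de^{-\gamma L}\le e^{-cd^2}.
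$$
\qed

\medskip

Let $\zeta=e^{-cd^2}$, with $c$ small enough for both lemmas. By symmetry we may assume that $R\ge5L$, and that the rectangle has its sides of length $T$ vertically above $0$ and $Re_1$, from height $0$ to height $T$. Let $m=\lfloor R/L\rfloor-1$. Let $\Omega$ be the union of the blocks within distance $m$ of the block $B_0$ containing $0$. Then $Re_1\notin\Omega$.

For $x\in\Omega$ and $0\le t<T$, multiply the link from $(x,t)$ to $(x,t+1)$ by a spin $s_{x,t}$. This multiplies the holonomy of the rectangle by $\prod_ts_{0,t}$, and changes $e^H$ according to (\ref{spins}). The Gibbs property therefore gives
\begin{equation}\label{layers}
|W(R,T)|\le\E\prod_{t=0}^{T-1}|\langle s_0\rangle_t|,
\end{equation}
where $\langle\cdot\rangle_t$ refers to (\ref{spins}) on $\Omega$ with boundary condition $1$. With boundary condition $\omega$ the mean is $\omega\langle s_0\rangle_t$. So $|\langle s_0\rangle_t|$ is at most $2/|1-\omega|$ times the probability of disagreement at $0$ in any coupling of the two systems.

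We couple them by a block version of disagreement percolation \cite{BergMaes}. Initially the blocks outside $\Omega$ are declared {\em failed}. As long as there is an unrevealed block $B$ at distance exactly $2$ from the failed set, reveal it in both systems, using an optimal coupling of the conditional laws. Declare it failed if $(B,t)$ is bad or the two outcomes differ. When $B$ is revealed, $B^+$ contains no failed block. So Lemma \ref{lem-mix}, applied after conditioning further on the spins outside $B^+$, shows that a good block fails with conditional probability at most $\zeta$.

When the procedure stops, the blocks at distance $2$ from the failed set agree, and they shield all more distant blocks. So we can complete the coupling with agreement at $0$ unless $B_0$ is within distance $1$ of the failed set. In that case a path of failed blocks, with steps of length at most $2$, leads from within distance $1$ of $B_0$ to the outside of $\Omega$.

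Thin this path by jumping from the current block to the successor of the last block within distance $2$ of it. This gives a {\em chain} of $j=\lfloor m/4\rfloor$ failed blocks in $\Omega$, at pairwise distance at least $3$ and consecutive distance at most $4$. There are at most $9^{dj}$ possible chains. Given the configuration $U$, all blocks of a chain fail with probability at most $\zeta^{\#\text{good}}$.

Fix a chain for each $t$, and sum over the possible sets of bad pairs among the $jT$ pairs $(B,t)$. Lemma \ref{lem-bad} gives $\E\,\zeta^{\#\text{good}}\le(2\zeta)^{jT}$. Hence by (\ref{layers})
$$
|W(R,T)|\le\left(\frac2{|1-\omega|}\right)^T\big(9^d\cdot2\zeta\big)^{jT}.
$$
Since $j\ge R/(9d^2)$, this is at most $e^{-c'RT}$ for large $d$. \qed

\section{Proof of Theorem \ref{thm-main}(b)}\label{sec-per}

By Theorem \ref{thm-RP} and the Krein--Milman theorem, we may assume that $\mu$ is extreme among translation-invariant Gibbs states. We attach independent uniform {\em labels} in $[0,1]$ to the sites. They serve only to break ties, and they preserve symmetry and reflection positivity.

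Any $L^2$ function invariant under a non-zero multiple of some $e_i$ is then constant. Indeed, it does not depend on the labels, which are mixing. By (\ref{invariant}) it is invariant under the reflections in all mirrors not parallel to $e_i$, so it is periodic. Conditioning on a level set of positive probability gives a periodic Gibbs state. That state is translation invariant by Theorem \ref{thm-RP}, and so equals $\mu$.

We first show that reflection positivity forces block averages to have small variance. We then use this to coarse-grain an almost flat connection on $\Z^7$, and finally we obtain such a connection from (\ref{stability}).

\medskip

The next lemma is an infrared bound for arbitrary local observables. The use of diagonal mirrors for such bounds is known from the Ising model \cite{ADC}. Let $n\ge3$, and let the automorphisms of $\Z^n$ act orthogonally on a real Hilbert space $\cH$. Suppose that $\cH$ has subspaces $\cH_X$, increasing in $X\subseteq\R^n$, with $\gamma\cH_X=\cH_{\gamma X}$. Suppose also that $\ip f{\theta f}\ge0$ whenever $f\in\cH_\HH$ and the closed half-space $\HH$ is bounded by the mirror of $\theta$. Let $t_i$ be translation by $2e_i$, let $A_i=K^{-1}\sum_{j=0}^{K-1}t_i^j$, and let $P$ be the projection onto the vectors fixed by all $t_i$.

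\begin{lemma}\label{lem-IR}
Let $f\in\cH_{[-r,r]^n}$, with $r\ge1$ an integer. There is $C=C(n,r)$ such that for all $K$
\begin{equation}\label{IRa}
\|A_1\cdots A_nf-Pf\|\le CK^{1-n/2}\|f\| .
\end{equation}
If $f$ is odd under $x_1\mapsto-x_1$, then also
\begin{equation}\label{IRb}
\|A_2\cdots A_nf\|\le CK^{(1-n)/2}\|f\| .
\end{equation}
\end{lemma}

\pf
Take a mirror, and let $t$ be the translation by $\pm2e_i$ or $\pm e_i\pm e_j$ that is normal to it and points into $\HH$. For the form $\ip{\theta u}v$ on $\cH_\HH$, the map $t$ is symmetric. It is non-negative, by positivity for the neighbouring parallel mirror. It is a contraction, by iterating Cauchy--Schwarz. So for $u,v\in\cH_\HH$ and $j\ge0$,
\begin{equation}\label{spectral}
\ip{\theta u}{t^jv}=\int_0^1\lambda^j\,d\nu(\lambda),
\end{equation}
where $\nu$ has total variation at most $\|u\|\|v\|$, and $\nu\ge0$ if $u=v$. It follows that $|\ip u{(t-1)^nv}|\le C(1+w)^{-n}\|u\|\|v\|$ if the supports of $u$ and $v$ are separated by a slab of width $w$ normal to $t$.

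Let $f_y=t_2^{y_2}\cdots t_n^{y_n}f$, and let $|y|=|y_i|$ be the largest coordinate. The supports of $f$ and $f_y$ are separated by at least $|y|-C$ both in direction $e_i$ and in direction $e_1+e_i$. If $t$ is translation by $e_1+e_i$, then $t_1-1=t_i^{-1}\big((t^2-1)-(t_i-1)\big)$. Each term in the binomial expansion of $(t_1-1)^{2n}$ is therefore divisible by $(t-1)^n$ or by $(t_i-1)^n$. Hence
$$
|\ip f{t_1^{-n}(t_1-1)^{2n}f_y}|\le C(1+|y|)^{-n}\|f\|^2 .
$$
This is summable over $y\in\Z^{n-1}$. So $g=A_2\cdots A_nf$ satisfies $\|(t_1-1)^ng\|^2\le C\delta$, where $\delta=K^{1-n}\|f\|^2$.

Splitting $f$ into two parts, assume that $x_1\mapsto-x_1$ multiplies $f$ by $\sigma=\pm1$. Put $c(j)=\sigma\ip g{t_1^jg}$ and $\rho=2r$. The sequence $c$ is even, and its differences of order $2n$ are $O(\delta)$. By (\ref{spectral}), $c(j)=\int\lambda^{j-\rho}d\nu$ for $j\ge\rho$, with $\nu\ge0$. Let $a_i=\int(1-\lambda)^id\nu\ge0$. Newton's interpolation formula gives
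$$
c(\rho-k)=a_0+\sum_{i=1}^{2n-1}\binom{k+i-1}ia_i+O(\delta)\qquad(1\le k\le2\rho).
$$
For $k=2\rho$ the left side is $a_0$. So $a_i=O(\delta)$ for $1\le i<2n$. It follows that $c(j)=a_0+O((1+j)\delta)$ for all $j\ge0$.

If $\sigma=-1$, then $\|g\|^2=-c(0)\le C\delta$, which is (\ref{IRb}). In both cases $\|(t_1^K-1)g\|^2\le CK\delta$, and the same holds in each direction. So replacing $K$ by $2K$ changes $A_1\cdots A_nf$ by at most $CK^{1-n/2}\|f\|$. Summing over doublings and using the mean ergodic theorem gives (\ref{IRa}). \qed

\medskip

The lemma applies to $L^2(\mu)$, for any $n$ of the coordinates and any sublattice $L\Z^n$, with $\cH_X$ consisting of the functions of the links and labels that project into $LX$. In this case $Pf=\E f$, and the constant depends on neither $d$ nor $L$.

Identify $\Z^7$ with $\Z^7\times\{0\}\subset\Z^d$. A {\em connection} is a family $V_{xy}=V_{yx}^*\in U(r)$, with $r\le N$, indexed by the links of $\Z^7$. We require that $V_{xy}$ be a function of the links of $\Z^d$ that project into the segment $xy$, and that the family be equivariant under the automorphisms of $\Z^7$. Norms of $r\times r$ matrices are normalized as before. For a matrix $M$ of operator norm at most $1$, let $\pol M$ be its unitary polar factor if $M$ is invertible, and $1$ otherwise. Then $\|M-\pol M\|\le C\|1-M^*M\|$.

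For $R\ge1$ let $y=-Re_1+2e_2$ and $y'=Re_1+2e_2$. Let $\theta_2$ be the reflection in $x_2=0$, and let $\sigma$ and $\sigma'$ be the straight paths from $y$ to $\theta_2y$ and from $y'$ to $\theta_2y'$.

\begin{lemma}\label{lem-cap}
There are $e_*>0$ and $C_1\ge1$, depending only on $N$, with the following property. Suppose that $0<e\le e_*$ and that a connection satisfies $\E\|V_p-1\|^2\le e^2$. Then for each $R$ there is a $U(r)$-valued function $\Psi$, of the labels and the $V_{xx'}$ in $\{x_2\ge2,\ |x_1|\le C_1R\}$, such that
$$
\E\big\|\Psi\,V_{\sigma'}\,(\theta_2\Psi)^*\,V_\sigma^*-1\big\|\le C_1e .
$$
\end{lemma}

\pf
Fix a large even $K\ge16$, and put $L_k=K^k$, $\delta=\sqrt e$ and $e_k=2^{-k}e$. The links and plaquettes of $L_k\Z^7$ will be called $k$-links and $k$-plaquettes. We construct fields $V^k$ on the $k$-links, starting with $V^0=V$, by a variant of Ba{\l}aban's averaging \cite{Bal}. Below, $C$ does not depend on $K$ and $C_K$ may; neither depends on $k$, $e$, $d$ or $\mu$. We often use the lattice Stokes inequality: if a loop bounds a disc of plaquettes, then the distance of its holonomy from $1$ is at most the sum of their $\|V_p-1\|$.

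\medskip\noindent{\em The construction.}
Work in units in which $L_k=1$, and write $V$ for $V^k$. Put $Y_p=\|V_p-1\|{\bf 1}_{\{\|V_p-1\|>\delta\}}$. For $x\in K\Z^7$ let $Q_x=x+[-2K,2K]^7$. The ranks of the labels at the $14$ neighbours of $x$ determine, equivariantly, an ordering and orientation of the axes. Join points of $Q_x$ by changing the coordinates in this order.

Given $v\in Q_x$ and a link $\ell=uu'$ of $Q_x$, the loop $v\to u\to u'\to v$ bounds a strip of distinct plaquettes. Let $Y(\ell)$ be the sum of $Y_p$ over the strip. Choose $v$ to minimize $\sum_\ell Y(\ell)$, breaking ties lexicographically. For uniform $v$ and $\ell$, a given plaquette lies in the strip with probability $O(K^{-6})$, because this prescribes six coordinates. So our choice satisfies
\begin{equation}\label{base}
\sum_{\ell\subset Q_x}Y(\ell)\le CK\sum_{p\subset Q_x}Y_p .
\end{equation}
Let $g_x(u)$ be the holonomy of $x\to v\to u$. For neighbours $x,x'$ in $K\Z^7$ and $z\in(2\Z)^7\cap[-K,K]^7$, put
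$$
P_z=g_x(x+z)\,V_{[x+z,\,x'+z]}\,g_{x'}(x'+z)^*,\qquad V^{k+1}_{xx'}=\pol(\avg_zP_z),
$$
where the middle factor is the holonomy of the straight path.

The field $V^k$ is equivariant under the automorphisms of $L_k\Z^7$. Its value on a $k$-link depends only on $V^0$ and the labels within sup-distance $3L_k$ of that link. By Stokes, $V^{k+1}_{xx'}$ differs from the straight $V^k$-holonomy by at most $C_K\sum\|V^k_p-1\|$, summed over $p\subset Q_x\cup Q_{x'}$.

\medskip\noindent{\em Ascents.}
An {\em ascent} from $u\in\Z^7$ is a path made of boundedly many $0$-links, then boundedly many $1$-links, and so on up to $k$-links. Its $j$th part starts in $L_j\Z^7$, and the bound is independent of $j$ and $k$. Two ascents from $u$ with the same endpoint have holonomies differing by at most
\begin{equation}\label{ascent}
C_K\sum_{j\le k}\cD_j(u),
\end{equation}
where $\cD_j(u)$ is the sum of $\|V^j_p-1\|$ over the $j$-plaquettes within $C_KL_j$ of $u$, and $C_K$ also depends on the bound. To see this, join the starting points of the two $j$th parts by a shortest path of $j$-links, for each $j$. Consecutive rungs enclose a loop of boundedly many $j$-links and $(j+1)$-links. Replace the latter by straight paths and apply Stokes.

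Let $\HH=\{h\ge0\}$ be bounded by a mirror, where $h$ is $\pm x_i$ or $\pm x_i\pm x_j$ plus an integer. Let $u\in\HH$, and let $x\in L_k\Z^7$ be within $O(L_k)$ of $u$, with $h(x)\ge8L_k$. Then some ascent from $u$ to $x$ has holonomy depending only on $V^0$ and the labels in $\HH$. Indeed, for $j<k$ we use $j$-links to move away from the mirror and on to a point of $L_{j+1}\Z^7$ with $h\ge8L_{j+1}$.

\medskip\noindent{\em One step.}
We claim that if $K$ is large, and then $e_*$ is small, we have
\begin{equation}\label{decay}
\E\|V^k_p-1\|^2\le e_k^2\qquad\text{for all }k .
\end{equation}
Assume this up to level $k$, and return to units in which $L_k=1$. Consider the $(k+1)$-plaquette $[0,K]^2$ in directions $1$ and $2$, with holonomy $V'$. With sums over the plaquettes of $[-2K,3K]^7$, put
$$
\cD=\sum\|V_p-1\|,\qquad s=\cD-\sum Y_p\le C_K\delta,\qquad\bar Y=K^{-7}\sum Y_p .
$$

For a link $\ell=uu'$ of $Q_x$, Stokes gives $\|g_x(u)V_{uu'}g_x(u')^*-1\|\le s+Y(\ell)$. These quantities control the difference between $P_z$ and $g_xg_{x'}^*$ at $x'+z$. Together with their analogues for $x'$, they also control the change in $g_xg_{x'}^*$ across a link. So $\|P_z-P_{z'}\|$ is at most $C_Ks$ plus a sum of $Y(\ell)$'s along the two straight paths and along a coordinate-by-coordinate path from $x'+z$ to $x'+z'$. For uniform $z$ and $z'$, each link is used with probability $O(K^{-6})$. Using (\ref{base}) and $\|P_z-P_{z'}\|\le2$, we get
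$$
\avg_{z,z'}\|P_z-P_{z'}\|^2\le C_Ks^2+CK^2\bar Y .
$$

Up to a constant, this variance bounds the error in dropping $\pol$ on the four sides of $V'$. It also bounds the error in replacing the product of the four averages by the average of the products. For each $z$ the product of the four $P_z$ is conjugate to the holonomy around $z+[0,K]^2$, which is an ordered product of conjugates of the $V_p$ in that square. Replace the factors with $Y_p\ne0$ by $1$, at an average cost of $CK^2\bar Y$, and expand the rest to first order. With
$$
\Omega_p=\tfrac12(V_p-V_p^*)\,{\bf 1}_{\{\|V_p-1\|\le\delta\}}
$$
we obtain
\begin{equation}\label{linear}
\|V'-1\|\le\Big\|\avg_z\sum_{p\subset z+[0,K]^2}\widetilde\Omega_p\Big\|+CK^2\bar Y+C_Ks\cD .
\end{equation}
Here $\widetilde\Omega_p$ is $\Omega_p$ conjugated by the holonomy of a fixed path from the origin. Changing these paths only affects the last term.

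The last term has $L^2$ norm at most $C_K\delta e_k$. Next, $\E Y_p\le e_k^2/\delta\le\delta e_k$ and $\E Y_p^2\le e_k^2$. Splitting the plaquettes by direction and parity, (\ref{IRa}) with $n=7$ shows that $K^2\bar Y$ has $L^2$ norm at most $C(K^2\delta+K^{-1/2})e_k$. We show below that the first term has $L^2$ norm at most $(CK^{-1}+o(1))e_k$ as $e\to0$ with $K$ fixed, uniformly in $k$, $d$, $\mu$ and the connection. For large $K$ and small $e$ the total is then at most $e_k/2$, which proves (\ref{decay}).

\medskip\noindent{\em The linear term.}
Take any sequence of instances with $e\to0$. For oriented $k$-plaquettes $p$ and $p'$ and a path $\gamma$ between their base points, consider
$$
e_k^{-2}\,\E\ip{\Omega_p}{V_\gamma\Omega_{p'}V_\gamma^*}.
$$
These numbers are bounded by $1$. By Stokes and $\|\Omega_p\|\le\delta$, they change by $O(\delta)$ when $\gamma$ or the base points are changed. Along a subsequence they therefore converge to a positive semi-definite kernel, which is invariant under the automorphisms of $\Z^7$. Write the limit as $\ip{\phi_p}{\phi_{p'}}$ in a Hilbert space $\cH$. Then $\|\phi_p\|\le1$, and reversing $p$ changes the sign of $\phi_p$. Let $\cH_X$ be spanned by those $\phi_p$ for which the $4$-neighbourhood of $p$ lies in $X$.

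We check reflection positivity. Take a finite combination $f$ of the $\phi_p$ in $\cH_\HH$; constants may now depend on $f$. Let $\Phi$ be the same combination of the $\Omega_p$, transported within $\{h\ge8\}$ to a point $x$ of that set. Return to the original units. Let $u$ be a site on the mirror within $O(L_k)$ of $x$, and let $\Psi_u$ be the holonomy of an ascent from $u$ to $x$ that depends only on $\HH$. Reflection positivity of $\mu$ gives
$$
\E\ip{\Psi_u\Phi\Psi_u^*}{\theta(\Psi_u\Phi\Psi_u^*)}\ge0 .
$$
By (\ref{ascent}) we may replace $\Psi_u^*\,\theta\Psi_u$ in this expression by the holonomy of a fixed path of $k$-links from $x$ to $\theta x$. The result, divided by $e_k^2$, tends to $\ip f{\theta f}$. The error is at most
\begin{equation}\label{error}
C_K\,\E\Big[\|\Phi\|\,\|\theta\Phi\|\sum_{j\le k}\cD_j(u)\Big].
\end{equation}

Average over $u$ in a three-dimensional cube of side $L_k$, lying in the mirror, with a corner in $L_k\Z^7$ and edges along three coordinates that do not occur in $h$. For $j<k$, enlarge the radius in $\cD_j$ and round $u$ to a lattice of spacing $2L_j$. Then (\ref{IRa}) with $n=3$ bounds the average of $\cD_j(u)$ by $C_Ke_j$ plus a variable of $L^2$ norm at most
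$$
C_K(L_j/L_k)^{1/2}e_j\le C_K2^{j-k}e_k .
$$
For $j=k$ this is immediate. So the average of $\sum_j\cD_j(u)$ is at most $C_Ke$ plus a variable of $L^2$ norm at most $C_Ke_k$. Now $\|\Phi\|\le C\delta$ and $\E\|\Phi\|^2\le Ce_k^2$. Hence the average of (\ref{error}) is at most $C_K(e+\delta)e_k^2=o(e_k^2)$, and $\ip f{\theta f}\ge0$.

Lemma \ref{lem-IR} thus applies to $\cH$. Let $\psi$ be the sum of the four $\phi_p$ in $[-1,1]^2$, oriented alike. It is odd under $x_1\mapsto-x_1$. Tile $z+[0,K]^2$ by $K^2/4$ squares of side $2$, and average first over $z_2,\ldots,z_7$. By (\ref{IRb}),
$$
\Big\|\avg_z\sum_{p\subset z+[0,K]^2}\phi_p\Big\|\le CK^2K^{-3}.
$$
Since the sequence was arbitrary, this is the required bound on the first term of (\ref{linear}).

\medskip\noindent{\em The function $\Psi$.}
Let $k$ be least with $L_k\ge R$, and let $x$ be the point with second coordinate $10L_k$ and other coordinates $0$. Take ascents from $y$ and from $y'$ to $x$ that depend only on $\{x_2\ge2\}$. Let $\Psi$ be the holonomy of the first followed by the reverse of the second.

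Fix a path $\gamma$ of $20$ $k$-links from $x$ to $\theta_2x$. Use (\ref{ascent}) to compare the first ascent followed by $\gamma$ with $\sigma$ followed by the mirror image of that ascent. Do the same at $y'$. The loop in the statement then has holonomy within $C_K\sum_j(\cD_j(y)+\cD_j(y'))$ of $1$. By (\ref{decay}) this has expectation at most $C_Ke$. \qed

\medskip

We now return to the original links.

\begin{lemma}\label{lem-seed}
There are $d_0$ and $c>0$ such that, for $d\ge d_0$, $b\ge b_*+\varepsilon$ and $R\ge1$, there is an $N\times N$ matrix $\widehat\Psi$ of operator norm at most $1$, depending only on the links and labels in $\{x_2\ge2,\ |x_1|\le C_1R\}$, with
\begin{equation}\label{seed}
\E\re\tau\big(\widehat\Psi\,U_{\sigma'}\,(\theta_2\widehat\Psi)^*\,U_\sigma^*\big)\ge c .
\end{equation}
\end{lemma}

\pf
Fix $e=\min(e_*,1/(2C_1))$. By (\ref{variational}) and Theorem \ref{thm-bound}, $\E\re\tau(U_p)\ge4\varphi(b)/b$. Conditioning Haar measure on a small neighbourhood of $1$ shows that the right side tends to $1$ as $b\to\infty$. So there is a $B>b_*+\varepsilon$, independent of $d$, such that $\E\|U_p-1\|^2\le e^2$ for $b\ge B$. In that range we apply Lemma \ref{lem-cap} with $V=U$ and take $\widehat\Psi=\Psi$. This gives (\ref{seed}) with $1/2$ in place of $c$.

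For $b\le B$, put $m_0^4=4\varphi(b_*+\varepsilon)/B>0$. Suppose that (\ref{seed}) with $c=m_0^8/(4N)$ cannot be achieved along some sequence of instances with $d\to\infty$. Write $\approx$ for equality up to a term that tends to $0$ in probability.

Comparing (\ref{stability}) with $F(\beta)\ge\varphi(b)$ gives $\E\,\Xi\to0$ and $\E q(M_\ell)\ge m_0^4-o(1)$. So $Q_{xu}\approx Q_{xu'}$ for perpendicular links at $x$, and $M_{xu}M_{uw}\approx M_{xu'}M_{u'w}$ around each plaquette. In particular, opposite links of a plaquette have asymptotically equal singular values.

Let $f$ be the $i$th singular value of $M_\ell$, for a link in direction $4$. Apply (\ref{IRa}) in directions $1,2,3$. For fixed $K$ we have $A_1A_2A_3f\approx f$, so the variance of $f$ is at most $C/K+o(1)$. Along a subsequence the singular values therefore converge in probability to constants. Let $m\ge m_0$ be the largest of these and $r$ its multiplicity.

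For a link $xu$ of $\Z^7$, define $M'_{xu}$ in the same way as $M_{xu}$, but using only the staples in directions greater than $7$. For $x\in\Z^7$, define $Q_x$ in the same way as $Q_{x,x+e_8}$, but using only the staples in directions greater than $8$. Then $M'_{xu}\approx M_{xu}$ and $Q_x\approx Q_{xu}$. Let $E_x$ be an $N\times r$ matrix of orthonormal eigenvectors for the $r$ largest eigenvalues of $Q_x$, chosen by a fixed measurable rule. Then
$$
V_{xu}=\pol(E_x^*M'_{xu}E_u)
$$
is a connection.

We have $Q_xM_{xu}\approx M_{xu}Q_u$ and $M_{xu}^*M_{xu}\approx Q_u$. The top $r$ eigenvalues of $Q_x$ tend to $m^2$ and are separated from the others. It follows that
\begin{equation}\label{intertwine}
M_{xu}E_u\approx mE_xV_{xu}.
\end{equation}
Applying this along both halves of a plaquette gives $V_p\approx1$. So Lemma \ref{lem-cap} applies for large $d$, and we put $\widehat\Psi=E_y\Psi E_{y'}^*$.

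Neither $\widehat\Psi$ nor its mirror image depends on the $U_\ell$ with $\ell$ in $\Z^7$. No two of the eight links of $\sigma$ and $\sigma'$ lie in a common plaquette. So, given everything else, they are independent with means $M_\ell$, and we may replace them by these means in (\ref{seed}). By (\ref{intertwine}) the left side of (\ref{seed}) is then at least
$$
\frac rN\,m^8(1-C_1e)-o(1)\ge\frac{m_0^8}{2N}-o(1),
$$
uniformly in $R$. This is a contradiction. \qed

\medskip

It remains to pass to rectangles. Suppose that a mirror cuts a loop into two arcs, with holonomies $\alpha$ and $\alpha'$ that depend on opposite half-spaces and run between the same two points of the mirror. Reflection positivity, applied to the matrix entries, gives
\begin{equation}\label{CS}
\big(\E\ip\alpha{\alpha'}\big)^2\le\E\ip\alpha{\theta\alpha}\;\E\ip{\alpha'}{\theta\alpha'} .
\end{equation}

For even $j\ge0$, let $w(j)$ be the left side of (\ref{seed}) after $\widehat\Psi$ has been translated to height $j$ in direction $2$, its mirror image to height $-j$, and the two straight sides adjusted to length $2j$. Then $0\le w(j)\le1$ and $w(2)\ge c$. Using the mirror $x_2=2$ in (\ref{CS}) gives $w(j)^2\le w(j-2)w(j+2)$. Hence $w(j)\ge c^{j/2}$ for $j\ge2$.

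Choose an even $j$ with $C_1R\le j\le C_1R+2$. The two copies of $\widehat\Psi$ then depend only on the wedges $x_2\ge|x_1|$ and $x_2\le-|x_1|$ respectively. The mirrors $x_1=\pm x_2$ cut the loop at the four points $(\pm R,\pm R)$.

Apply (\ref{CS}) with the mirror $x_1=x_2$. Keep the arc that contains the straight side from $(R,R)$ to $(R,-R)$, and bound the other factor by $1$. The part of the resulting loop in $x_1+x_2\ge0$ consists of two sides of the square $[-R,R]^2$. A second application, with the mirror $x_1=-x_2$, produces the whole square. Thus
$$
W(2R,2R)\ge w(j)^4\ge e^{-CR}.
$$

Finally, (\ref{CS}) shows that on even integers $W$ is non-negative and log-convex in each argument. Being bounded, it is non-increasing in each. For even $R$ and $T$ with maximum $M$ we conclude that $W(R,T)\ge W(M,M)\ge e^{-C(R+T)}$. \qed

\end{document}
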